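# The K-theoretic Farrell–Jones conjecture implies the hermitian one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a group which satisfies the Farrell–Jones conjecture for the K-theory of stable categories satisfies it for every finitary Karoubi-localizing invariant of Poincaré categories, with arbitrary coefficients. This covers L-theory and Grothendieck–Witt theory, and is unconditional for hyperbolic, CAT(0), virtually solvable and mapping class groups. The proof uses a multiplicative norm from stable to Poincaré categories, which is exact up to hyperbolic terms.

As an application, we extend the twisted Shaneson splitting of Levin–Nocera–Saunier from the circle to all finite non-positively curved complexes, for every bordism-invariant Karoubi-localizing functor, finitary or not. We also show that the K-theoretic conjecture with stable coefficients passes to overgroups of finite index.

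## 1. Introduction

Let $E$ be a Karoubi-localizing invariant of Poincaré categories, and let $F$ be a diagram of Poincaré categories indexed by the realization of a finite simplicial complex $K$. When $E$ is bordism-invariant, Levin, Nocera and Saunier [LNS25] realize the assembly map as the image of a Poincaré–Verdier projection $\Phi_F$. Their main theorem is the resulting exact sequence

$$E(\ker\Phi_F)\longrightarrow \operatorname*{colim}_{|K|}E\circ F\longrightarrow E\big(\operatorname*{colim}_{|K|}F\big).\tag{1.1}$$

They prove that the first term vanishes when $K$ is a circle by exhibiting a Lagrangian, and they observe that their construction breaks down for a wedge of two circles.

The purpose of this paper is to prove this vanishing for a large class of aspherical complexes. We deduce it from a statement which allows torsion in the fundamental group and does not require bordism-invariance.

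Let $G$ be a group acting on a stable or Poincaré category $\mathcal C$, and let $\mathcal F$ be a family of subgroups. The assembly map relative to $\mathcal F$ is

$$\operatorname*{colim}_{G/H\in\mathrm{Orb}_{\mathcal F}G}E(\mathcal C_{hH})\longrightarrow E(\mathcal C_{hG}).\tag{1.2}$$

We say that $G$ **satisfies $\mathrm{FJ}(\mathcal F)$** if (1.2) is surjective on $\pi_0$ whenever $E$ is nonconnective K-theory and $\mathcal C$ is a stable category with $G$-action. The K-theoretic Farrell–Jones conjecture with stable coefficients asserts that this map is an equivalence for the family $\mathcal{VC}$ of virtually cyclic subgroups.

Write $\mathcal F_2$ for the family of subgroups containing a member of $\mathcal F$ with index at most two. Note that $\mathcal{VC}_2=\mathcal{VC}$. Our main result, proved in §4.1, is the following.

**Theorem 1.1.** *Suppose that $G$ satisfies $\mathrm{FJ}(\mathcal F)$. For every Poincaré category with $G$-action and every finitary Karoubi-localizing invariant $E$, the assembly map relative to $\mathcal F_2$ is an equivalence.*

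*In particular, for every group, the K-theoretic Farrell–Jones conjecture with stable coefficients is equivalent to the Farrell–Jones conjecture for all finitary Karoubi-localizing invariants of Poincaré categories.*

The theorem applies to the functors $\mathrm L^{\langle-\infty\rangle}$ and $\mathbb{GW}$ of [HermKIV]. Taking perfect modules over a ring with involution, with the quadratic structure, gives the L-theoretic conjecture for group rings. The family $\mathcal F_2$ cannot be replaced by $\mathcal F$ (Remark 4.2).

Bunke, Kasprowski and Winges [BKW26] have verified the hypothesis for many groups, so the conclusion is unconditional for all of them (Corollary 4.1). For the sequence (1.1) we obtain the following in §4.2.

**Theorem 1.2.** *Let $G$ be a torsion-free group satisfying $\mathrm{FJ}(\mathcal{VC})$, and let $E$ be a bordism-invariant Karoubi-localizing invariant. Assume that $E$ is finitary, or that $BG$ has a finite model and $E_{\mathcal{VC}}G$ a finite-dimensional one. Then, for every diagram $F$ of Poincaré categories indexed by $BG$, the assembly map*

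$$\operatorname*{colim}_{BG}E\circ F\longrightarrow E\big(\operatorname*{colim}_{BG}F\big)$$

*is an equivalence.*

*In particular, $E(\ker\Phi_F)=0$ for every bordism-invariant Karoubi-localizing $E$ if $K$ is a finite connected complex which is locally CAT(0), or aspherical with hyperbolic fundamental group.*

The same method gives an inheritance property, proved in §4.3.

**Theorem 1.3.** *If a subgroup of finite index of $G$ satisfies $\mathrm{FJ}(\mathcal{VC})$, then so does $G$.*

Our strategy has two steps. First, $\mathrm{FJ}(\mathcal F)$ forces the vanishing of *any* finitary localizing invariant of stable $G$-categories which kills the categories induced from $\mathcal F$, even one that does not factor through homotopy orbits. Second, $\mathcal A\otimes\mathcal A^{\mathrm{op}}$ carries a natural Poincaré structure, and this norm $N\mathcal A$ preserves Karoubi sequences up to a hyperbolic term. If $W$ is the cofiber of the hermitian assembly map, we show that $\mathcal A\mapsto W(N\mathcal A\otimes\mathcal C)$ is an invariant to which the first step applies. Its value on finite spectra is $W(\mathcal C)$.

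The first step is due to Efimov [Efi25], who reformulates the K-theoretic conjecture as a generation statement for equivariant localizing motives. We give a direct proof by his method of resolutions with trace-class transition functors, because we need to extend it to invariants which are not finitary. The second step has a precedent in the L-theoretic transfer of Bartels–Lück [BL12], where multiplicative hyperbolic forms, unordered pairs of points and the family $\mathcal F_2$ all appear. For finite groups, norms of localizing motives are studied by Hilman–Ramzi [HR26].

For additive categories with involution, the L-theoretic conjecture is known for many groups by [BL12] and its successors, through geometric arguments parallel to the K-theoretic ones. It is observed in [HermKIV] that the K- and L-theoretic conjectures together imply the one for $\mathbb{GW}$. Winges has announced in a lecture [Win22] an approach to Poincaré coefficients for finitely $\mathcal F$-amenable groups; we know of no written account. To our knowledge, the implication from K-theory to L-theory is new, and Theorem 1.2 was available only for the circle and for what follows by iterating that case.

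Two questions remain open. Our hypothesis concerns all stable categories, and we do not know whether additive coefficients would suffice. We also do not know whether the assumption on $E_{\mathcal{VC}}G$ in Theorem 1.2 can be dropped. Finally, we require Karoubi-localizing invariants where [LNS25] allows Verdier-localizing ones. This is the usual restriction to the decoration $\langle-\infty\rangle$; compare [FJL02].

**Conventions.** Categories are $\infty$-categories, and we use the language of [HermKI, HermKII]. Small stable and Poincaré categories are taken idempotent-complete, and their colimits and tensor products are completed accordingly. This loses nothing, since our invariants invert idempotent completion.

A *localizing invariant* is a functor to a stable category which vanishes on $0$ and sends Karoubi (resp. Poincaré–Karoubi) sequences to exact sequences. It is *finitary* if its target is cocomplete and it preserves filtered colimits; it then preserves all direct sums.

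We write $\mathbb K$ for nonconnective K-theory, $\mathbf 1$ for the category of finite spectra, and $\operatorname{map}$ for mapping spectra. An exact functor $f$ induces an adjunction $f_!\dashv f^*$ on the categories $\operatorname{Ind}(\mathcal A)=\operatorname{Fun}^{\mathrm{ex}}(\mathcal A^{\mathrm{op}},\mathrm{Sp})$.

## 2. Localizing invariants of stable categories with group action

### 2.1. Recollections and acyclic invariants

A *$G$-category* is a stable category with $G$-action, that is, a diagram indexed by $BG$. *Poincaré $G$-categories* are defined likewise. Karoubi sequences of either kind are detected by forgetting the action. We write $\operatorname{Fun}_G(\mathcal A,\mathcal X)=\operatorname{Fun}^{\mathrm{ex}}(\mathcal A,\mathcal X)^{hG}$.

For a $G$-set $S$, let $S\otimes\mathcal X=\bigoplus_S\mathcal X$ with the diagonal action. Then $(G/H\otimes\mathcal X)_{hG}\simeq\mathcal X_{hH}$, which gives the functoriality in (1.2).

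The image of $\iota\colon\mathcal X\to\mathcal X_{hG}$ generates the target. There is a natural equivalence $\operatorname{Ind}(\mathcal X_{hG})\simeq\operatorname{Ind}(\mathcal X)^{hG}$ under which $\iota^*$ is the forgetful functor, and $\iota^*\iota_!\simeq\bigoplus_{g\in G}g$. In particular

$$\operatorname{map}(\iota x,\iota y)\simeq\bigoplus_{g\in G}\operatorname{map}(x,gy).$$

Thus $(-)_{hG}$ preserves fully faithful functors. As it preserves cofibers, it preserves Karoubi sequences. The same holds for tensoring with a stable category.

**Definition 2.1.** A localizing invariant $V$ of (Poincaré) $G$-categories is *$\mathcal F$-acyclic* if $V(S\otimes\mathcal X)=0$ for every $\mathcal X$ and every $G$-set $S$ with stabilizers in $\mathcal F$.

We say that $\mathcal X$ is *graded* by a $G$-set $S$ if it is generated by pairwise orthogonal thick subcategories $(\mathcal X_s)_{s\in S}$ with $g\mathcal X_s=\mathcal X_{gs}$. In the Poincaré case, each $\mathcal X_s$ must also be stable under the duality.

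**Lemma 2.2.** *If $\mathcal X$ is graded by $S$, then it is a retract of $S\otimes\mathcal X$.*

*Proof.* Let $\pi\colon S_{hG}\to BG$ be the projection. The $\mathcal X_s$ form a subfunctor of $\pi^*\mathcal X$. Left Kan extension along $\pi$ gives equivariant functors $\bigoplus_s\mathcal X_s\to S\otimes\mathcal X\to\mathcal X$. Their composite is fully faithful and generates, so it is an equivalence. In the Poincaré case it also identifies the quadratic functors, since the bilinear part vanishes on $\mathcal X_s\times\mathcal X_t$ for $s\ne t$. ∎

**Lemma 2.3.** *Let $V$ be a localizing invariant of $G$-categories. There is a map*

$$\mathbb K(\operatorname{Fun}_G(\mathcal A,\mathcal X))\longrightarrow\operatorname{map}(V\mathcal A,V\mathcal X),$$

*natural in $\mathcal X$, which sends the class of a functor $f$ to $V(f)$.*

*Proof.* Recall that $\mathbb K$ is the initial spectrum-valued localizing invariant under $\mathcal Z\mapsto\Sigma^\infty_+\mathcal Z^\simeq$ [BGT13]. No condition on filtered colimits is needed: see [HLS22] for connective K-theory, and [HermKIV, Theorem A], in its version for stable categories, for the passage to $\mathbb K$.

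Apply this to the invariant $\mathcal Z\mapsto\operatorname{map}(V\mathcal A,V(\mathcal Z\otimes\mathcal A))$ and the transformation $z\mapsto V(z\otimes-)$. Then take $\mathcal Z=\operatorname{Fun}_G(\mathcal A,\mathcal X)$ and compose with the evaluation functor $\mathcal Z\otimes\mathcal A\to\mathcal X$. ∎

### 2.2. Trace-class functors and simplicial complexes

The arguments of this subsection adapt those of [Efi25] to the oplax colimits of [LNS25].

Let $\mathcal A$ be a $G$-category. Call an exact functor $d\colon\mathcal A\to\mathrm{Sp}$ *proper* if $\bigoplus_g d(gb)$ is a finite spectrum for every $b\in\mathcal A$. Let $\mathcal A^\vee\subset\mathcal A^{\mathrm{op}}$ be the thick $G$-subcategory of those $a$ for which $\operatorname{map}(a,-)$ is proper. Put

$$\operatorname{Tr}(\mathcal A,\mathcal X)=(\mathcal A^\vee\otimes\mathcal X)_{hG}.$$

This construction preserves filtered colimits and Karoubi sequences in $\mathcal X$. There are fully faithful functors, natural in $\mathcal X$,

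$$\operatorname{Tr}(\mathcal A,\mathcal X)\subset\operatorname{Ind}(\mathcal A^{\mathrm{op}}\otimes\mathcal X)^{hG}\simeq\operatorname{Fun}^{\mathrm{ex}}(\mathcal A,\operatorname{Ind}\mathcal X)^{hG}.$$

They send the generator $\iota(a\otimes x)$ to the equivariant functor induced from $\operatorname{map}(a,-)\otimes x$, namely

$$\theta_{a,x}\colon b\longmapsto\bigoplus_{g\in G}\operatorname{map}(ga,b)\otimes gx.$$

By properness, $\theta_{a,x}$ takes values in $\mathcal X$. Hence $\operatorname{Tr}(\mathcal A,\mathcal X)$ is the thick subcategory of $\operatorname{Fun}_G(\mathcal A,\mathcal X)$ generated by the $\theta_{a,x}$.

**Definition 2.4.** A $G$-functor $\mathcal A\to\mathcal X$ is *trace-class* if it belongs to $\operatorname{Tr}(\mathcal A,\mathcal X)$.

By naturality, trace-class functors are stable under postcomposition.

For a poset $P$, let $\mathbf 1[P]$ be the stable category it freely generates, so that $\operatorname{Fun}^{\mathrm{ex}}(\mathbf 1[P],\mathcal X)\simeq\operatorname{Fun}(P,\mathcal X)$. The $G$-category $G\otimes\mathbf 1[\Delta^1]$ corepresents $\mathcal X\mapsto\operatorname{Fun}(\Delta^1,\mathcal X)^\simeq$, a functor which is conservative and preserves filtered colimits. So $G$-categories form a compactly generated category, whose compact objects are generated by $G\otimes\mathbf 1[\Delta^1]$ under finite colimits and retracts.

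**Lemma 2.5.** *Let $u\colon\mathcal A\to\mathcal A'$ be a $G$-functor with compact source. If $f\colon\mathcal A'\to\mathcal X$ is trace-class, then so is $fu$.*

*Proof.* We claim that every proper $d\colon\mathcal A\to\mathrm{Sp}$ is a compact object of $\operatorname{Fun}^{\mathrm{ex}}(\mathcal A,\mathrm{Sp})$.

For $\mathcal A=G\otimes\mathbf 1[\Delta^1]$, this category is $\prod_G\operatorname{Fun}(\Delta^1,\mathrm{Sp})$. A proper object has finitely many nonzero components, each an arrow of finite spectra, so it is compact.

Restriction along a $G$-functor preserves colimits and properness. If $\mathcal A$ is a finite colimit of $G$-categories $\mathcal A_j$, then $\operatorname{map}(d,e)$ is the finite limit of the $\operatorname{map}(d|_{\mathcal A_j},e|_{\mathcal A_j})$. If $r\colon\mathcal A''\to\mathcal A$ is a retraction, then $\operatorname{map}(d,e)$ is a natural retract of $\operatorname{map}(dr,er)$. So the claim passes to finite colimits and retracts, and holds for all compact $\mathcal A$.

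To prove the lemma we may assume that $f=\theta_{a',x}$. The functor $\operatorname{map}(a',u-)$ is proper, hence compact, hence of the form $\operatorname{map}(a,-)$ with $a\in\mathcal A^\vee$. Restriction along $u$ commutes with induction, so $fu\simeq\theta_{a,x}$. ∎

Let $X$ be a contractible simplicial complex such that $G$ acts freely on its set of simplices. The infinite join of copies of $G$ is an example. For a $G$-subcomplex $Y\subset X$, put

$$\mathcal B_Y=\mathbf 1[\operatorname{Face}(Y)^{\mathrm{op}}].$$

It is generated by the simplices of $Y$, and $\operatorname{map}(\sigma,\tau)$ is $\mathbb S$ if $\sigma\supseteq\tau$ and zero otherwise. Call $Y$ *cocompact* if it has finitely many orbits of simplices. Then $\mathcal B_X$ is the filtered colimit of the $\mathcal B_Y$ with $Y$ cocompact.

Since $X$ is contractible, a functor on $\operatorname{Face}(X)^{\mathrm{op}}$ which inverts all arrows is constant. So the quotient of $\mathcal B_X$ by the cofibers of the arrows $\sigma\to\tau$ is $\mathbf 1$. We obtain a Karoubi sequence of $G$-categories

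$$\mathcal N\longrightarrow\mathcal B_X\longrightarrow\mathbf 1.\tag{2.1}$$

**Lemma 2.6.** *Let $Y\subset X$ be cocompact.*

1. *Every $\mathcal F$-acyclic localizing invariant vanishes on $\mathcal B_Y$.*
2. *Every $G$-functor $f\colon\mathcal B_Y\to\mathcal X$ is trace-class.*

*Proof.* (1) Let $Y'$ be obtained from $Y$ by removing the orbit of a maximal simplex $\sigma$. A functor on $\operatorname{Face}(Y)^{\mathrm{op}}$ which vanishes on $Y'$ is the same as a family of objects indexed by $G\sigma$. So there is a Karoubi sequence $\mathcal B_{Y'}\to\mathcal B_Y\to G\otimes\mathbf 1$, and we conclude by induction.

(2) Each simplex $\sigma$ lies in $\mathcal B_Y^\vee$. Indeed, it has finitely many faces and the action is free, so for each $\tau$ there are finitely many $g$ with $g\tau\subseteq\sigma$.

Suppose that $f$ vanishes on the simplices outside a $G$-subcomplex $Y'$, and let $\sigma$ be maximal in $Y'$. The identity of $f(\sigma)$ induces a map $\theta_{\sigma,f(\sigma)}\to f$. Its source vanishes outside $Y'$, and it is an equivalence on $G\sigma$ by freeness. Its cofiber therefore vanishes outside $Y'\setminus G\sigma$. We conclude by induction on the number of orbits of simplices of $Y'$. ∎

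**Proposition 2.7.** *Write $\mathcal N$ as a filtered colimit of compact $G$-categories $\mathcal A_i$. For every $i$, some transition functor $\mathcal A_i\to\mathcal A_j$ is trace-class. If $X$ is countable, then $\mathcal N$ is the colimit of a sequence of trace-class functors.*

*Proof.* Let $f\colon\mathcal A_i\to\mathcal N$ be the canonical functor. By compactness, the composite $\mathcal A_i\to\mathcal B_X$ factors through some $\mathcal B_Y$ with $Y$ cocompact. It is therefore trace-class, by Lemmas 2.6 and 2.5.

Its image in $\operatorname{Tr}(\mathcal A_i,\mathbf 1)$ is zero, because this is a full subcategory of $\operatorname{Fun}_G(\mathcal A_i,\mathbf 1)$. Applying $\operatorname{Tr}(\mathcal A_i,-)$ to (2.1) gives a Karoubi sequence, so the composite comes from $\operatorname{Tr}(\mathcal A_i,\mathcal N)$. As $\mathcal N\to\mathcal B_X$ is fully faithful, $f$ is trace-class.

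Now lift $f$ to an object of some $\operatorname{Tr}(\mathcal A_i,\mathcal A_j)$. By compactness of $\mathcal A_i$, this lift agrees with the transition functor after enlarging $j$.

If $X$ is countable, then $\mathcal N$ has countably many objects up to equivalence, and its mapping spectra have countable homotopy groups. Such a stable category is $\aleph_1$-compact [RSW25, §3]. Since $G$ is countable, $\mathcal N$ is also $\aleph_1$-compact as a $G$-category. It is thus a sequential colimit of compact $G$-categories, and we pass to a subsequence. ∎

### 2.3. The vanishing theorem

For invariants which are not finitary, sequential colimits are handled by a telescope and a swindle, in the spirit of [RSW25].

**Lemma 2.8.** *Let $\mathcal N$ be the colimit of a sequence of $G$-functors $f_n\colon\mathcal A_n\to\mathcal A_{n+1}$, $n\ge0$. Let $s$ be the endofunctor of $\mathcal D=\bigoplus_n\mathcal A_n$ given by the $f_n$. If $V$ is a localizing invariant with $V(s)=0$, then $V(\mathcal N)=0$.*

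*Proof.* Let $\mathcal T$ be the $G$-category of sequences $x_n\in\mathcal A_n$ with maps $f_nx_n\to x_{n+1}$ which are equivalences for large $n$. Let $\mathcal T_0\subset\mathcal T$ consist of the sequences which are eventually zero. Define $u\colon\mathcal D\to\mathcal T$ and $v\colon\mathcal D\to\mathcal T_0$ on $a\in\mathcal A_n$ by

$$u(a)=(0,\dots,0,a,f_na,f_{n+1}f_na,\dots),\qquad v(a)=(0,\dots,0,a,0,0,\dots).$$

On the subcategory where the structure maps are equivalences from degree $m$ on, the functor $x\mapsto x_m$ has the fully faithful left adjoint $u|_{\mathcal A_m}$. It is thus a Karoubi projection. In the colimit over $m$ we obtain a Karoubi sequence $\mathcal T_0\xrightarrow{j}\mathcal T\to\mathcal N$.

We claim that $V(u)$ and $V(v)$ are equivalences. Suppose that $R_0=\mathrm{id},R_1,R_2,\dots$ are equivariant exact endofunctors, almost all of which vanish on any given object. Suppose also that each $R_n$ is an extension, in the same order for all $n$, of $R_{n+1}$ and a functor $C_n$. Summing these extensions gives

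$$\Big[\bigoplus_{n\ge0}R_n\Big]=\Big[\bigoplus_{n\ge1}R_n\Big]+\Big[\bigoplus_{n\ge0}C_n\Big]$$

in $\mathrm K_0$. By Lemma 2.3, $V(\bigoplus_nC_n)$ is the identity.

On $\mathcal T_0$, let $R_n$ replace the terms of degree less than $n$ by zero. Then $\bigoplus C_n=vw$, where $w(x)=(x_n)_n$, and $wv\simeq\mathrm{id}$.

On $\mathcal T$, let $R_nx$ be the cofiber of $(x_0,\dots,x_{n-1},f_{n-1}x_{n-1},\dots)\to x$. Then $\bigoplus C_n=uw'$, where $w'(x)=(\operatorname{cofib}(f_{n-1}x_{n-1}\to x_n))_n$ with $x_{-1}=0$, and $w'u\simeq\mathrm{id}$. This proves the claim.

Finally, the exact sequence of functors $us\to u\to jv$ gives $V(j)V(v)=V(u)-V(u)V(s)=V(u)$. So $V(j)$ is an equivalence. ∎

Part (A) of the next theorem is essentially Efimov's reformulation of the Farrell–Jones conjecture [Efi25].

**Theorem 2.9.** *Suppose that $G$ satisfies $\mathrm{FJ}(\mathcal F)$, and let $V$ be an $\mathcal F$-acyclic localizing invariant of $G$-categories. Then $V=0$ under either of the following assumptions:*

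* **(A)** *the invariant is finitary;*
* **(B)** *$BG$ has a finite model and $E_{\mathcal F}G$ has a finite-dimensional model.*

*Proof.* The invariants $V(-\otimes\mathcal X)$ satisfy the same assumptions, so it suffices to show that $V(\mathbf 1)=0$. In case (B), take for $X$ the universal cover of a finite simplicial model of $BG$. In both cases Lemma 2.6 gives $V(\mathcal B_X)=0$. By (2.1), it remains to show that $V(\mathcal N)=0$.

*Case (A).* For all $\mathcal A$ and $\mathcal X$, Lemma 2.3 gives a commutative square, with colimits taken over $S\in\mathrm{Orb}_{\mathcal F}G$:

$$\begin{array}{ccc}
\operatorname{colim}_S\mathbb K(\operatorname{Tr}(\mathcal A,S\otimes\mathcal X))&\longrightarrow&\operatorname{colim}_S\operatorname{map}(V\mathcal A,V(S\otimes\mathcal X))\\
\downarrow&&\downarrow\\
\mathbb K(\operatorname{Tr}(\mathcal A,\mathcal X))&\longrightarrow&\operatorname{map}(V\mathcal A,V\mathcal X).
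\end{array}$$

The left vertical map is the assembly map with coefficients in $\mathcal A^\vee\otimes\mathcal X$, so it is surjective on $\pi_0$. The upper right corner is zero. Hence $V$ sends trace-class functors to null maps. By Proposition 2.7 the ind-object $(V\mathcal A_i)_i$ is zero, and so is its colimit $V(\mathcal N)$.

*Case (B).* Write $\mathcal N$ as the colimit of a sequence of trace-class functors $f_n\colon\mathcal A_n\to\mathcal A_{n+1}$, and use the notation of Lemma 2.8. For a $G$-set $S$, put

$$\Pi(S)=\prod_n\operatorname{Tr}(\mathcal A_n,S\otimes\mathcal A_{n+1}).$$

There is a natural functor $\Pi(S)\to\operatorname{Fun}_G(\mathcal D,S\otimes\mathcal D)$. For $S=*$ it sends $(f_n)_n$ to $s$.

Triangulating and subdividing, choose a finite-dimensional semi-simplicial $G$-set $Y_\bullet$ which models $E_{\mathcal F}G$. Realization over $Y_\bullet$ is a finite colimit, and $\mathbb K$ commutes with products of stable categories [KW19]. Therefore

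$$|\mathbb K(\Pi(Y_\bullet))|\longrightarrow\mathbb K(\Pi(*))$$

is the product of the assembly maps with coefficients in $\mathcal A_n^\vee\otimes\mathcal A_{n+1}$. It is thus surjective on $\pi_0$. By Lemma 2.3, $V(s)$ lifts to $|\operatorname{map}(V\mathcal D,V(Y_\bullet\otimes\mathcal D))|=0$. We conclude by Lemma 2.8. ∎

## 3. The norm of a stable category

### 3.1. Karoubi sequences and linear parts

For a Poincaré category $\mathcal C$, we view the linear part $\Lambda_{\mathcal C}$ of its quadratic functor as an object of $\operatorname{Ind}(\mathcal C)$. We use the following facts.

* A map of quadratic functors is an equivalence if it is one on linear and bilinear parts. Both parts commute with colimits, and with restriction and left Kan extension along exact functors [HermKI, §§1.3–1.4].
* The tensor product of Poincaré categories preserves colimits in each variable, and $\Lambda_{\mathcal C\otimes\mathcal D}\simeq\Lambda_{\mathcal C}\boxtimes\Lambda_{\mathcal D}$ [HermKI, §§5.1–5.2, 6.2].
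* A colimit of Poincaré categories is the colimit of the underlying categories, equipped with the colimit of the left Kan extended quadratic functors [HermKI, §6.1].
* The hyperbolic functor $\operatorname{Hyp}$ is left adjoint to the forgetful functor, and $\Lambda_{\operatorname{Hyp}\mathcal A}=0$ [HermKI, §§2.2, 7.2].

**Lemma 3.1.** *Let $\mathcal C'\xrightarrow{i}\mathcal C\xrightarrow{p}\mathcal C''$ be Poincaré functors whose underlying sequence is Karoubi. They form a Poincaré–Karoubi sequence if and only if $\Lambda_{\mathcal C'}\to i^*\Lambda_{\mathcal C}$ and $p_!\Lambda_{\mathcal C}\to\Lambda_{\mathcal C''}$ are equivalences.*

*Proof.* By [HermKII, §1.3], the sequence is Poincaré–Karoubi exactly when the two analogous maps of quadratic functors are equivalences. So it suffices to see that they are always equivalences on the bilinear parts $B(x,y)=\operatorname{map}(x,Dy)$.

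For $i$, this holds because $i$ is fully faithful and preserves the duality. For $p$, left Kan extension of $B_{\mathcal C}$ in the first variable gives $B_{\mathcal C''}(-,p-)$. Extending in the second variable then gives $B_{\mathcal C''}$, because $p_!p^*\simeq\mathrm{id}$. ∎

**Lemma 3.2.** *The functor $\operatorname{Hyp}$ sends Karoubi sequences to Poincaré–Karoubi sequences. The functors $-\otimes\mathcal D$ and $(-)_{hG}$ preserve Poincaré–Karoubi sequences.*

*Proof.* The underlying sequences are Karoubi in each case, so we apply Lemma 3.1. For $\operatorname{Hyp}$ the linear parts vanish. For $-\otimes\mathcal D$, we take the external product of the two given equivalences with $\Lambda_{\mathcal D}$.

For orbits, $\Lambda_{\mathcal C_{hG}}\simeq(\iota_!\Lambda_{\mathcal C})_{hG}$, which gives the condition on $p$. The action permutes the summands of $\iota^*\iota_!\Lambda_{\mathcal C}\simeq\bigoplus_gg\Lambda_{\mathcal C}$ simply transitively, so $\Lambda_{\mathcal C}\to\iota^*\Lambda_{\mathcal C_{hG}}$ is an equivalence. The condition on $i$ follows, since $\iota^*$ is conservative. ∎

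### 3.2. Construction of the norm

The following is a many-object version of the Hill–Hopkins–Ravenel norm of a ring spectrum. We give details because we need its functoriality.

Let $\mathcal A$ be stable and let $M\colon\mathcal A^{\mathrm{op}}\times\mathcal A\to\mathrm{Sp}$ be exact in each variable. Equivalently, $M$ is an object of $\operatorname{Ind}(\mathcal A\otimes\mathcal A^{\mathrm{op}})$. Define a bilinear functor on $\mathcal A\otimes\mathcal A^{\mathrm{op}}$ by

$$B_M(a\otimes b,\,c\otimes d)=M(a,d)\otimes M(c,b).$$

More precisely, $B_M$ corresponds to the composite

$$(\mathcal A^{\mathrm{op}}\times\mathcal A)^2\xrightarrow{\ \tau\ }(\mathcal A^{\mathrm{op}}\times\mathcal A)^2\xrightarrow{M\times M}\mathrm{Sp}^2\xrightarrow{\ \otimes\ }\mathrm{Sp},$$

where $\tau$ exchanges the two copies of $\mathcal A$. This exchange is induced by the nontrivial automorphism of the $C_2$-set $C_2$. Hence $\tau$ is $C_2$-equivariant and restricts equivariantly to the identity on the diagonal. So $B_M$ is symmetric, and for $x=a\otimes b$ the spectrum $B_M(x,x)$ is $M(a,b)^{\otimes2}$ with the flip action.

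The functor $x\mapsto B_M(x,x)^{tC_2}$ is exact. The Tate diagonal [NS18, §III.1], applied to $M(a,b)$, therefore extends uniquely to a natural map $M(x)\to B_M(x,x)^{tC_2}$. Put

$$\mathsf Q_M(x)=M(x)\times_{B_M(x,x)^{tC_2}}B_M(x,x)^{hC_2}.$$

By [HermKI, §1.3], this is a quadratic functor with linear part $M$ and bilinear part $B_M$.

Each step commutes with restriction along exact functors in $\mathcal A$. After unstraightening, we obtain a functor from pairs $(\mathcal A,M)$ to hermitian categories. The mapping spectra make $\mathcal A\mapsto(\mathcal A,\operatorname{map}_{\mathcal A})$ functorial, so the following definition is functorial as well.

**Definition 3.3.** The *norm* of $\mathcal A$ is $N\mathcal A=(\mathcal A\otimes\mathcal A^{\mathrm{op}},\mathsf Q_{\operatorname{map}_{\mathcal A}})$.

**Lemma 3.4.** *The functor $N$ takes values in Poincaré categories and Poincaré functors. It preserves filtered colimits, and $N\mathbf 1$ is the tensor unit. If $S$ is a $G$-set with stabilizers in $\mathcal F$, then $N(S\otimes\mathcal X)$ is graded by a $G$-set with stabilizers in $\mathcal F_2$.*

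*Proof.* We have $B(a\otimes b,c\otimes d)\simeq\operatorname{map}(a\otimes b,d\otimes c)$. So pure tensors have duals, given by $D(c\otimes d)=d\otimes c$. On pure tensors the biduality map is an equivalence, and the functors $Nf$ preserve duals. These properties extend to the thick subcategory generated by the pure tensors, which is everything.

For a filtered colimit, the comparison functor is a Poincaré functor and an equivalence on underlying categories. It is an equivalence on linear parts because mapping spectra in a filtered colimit are the colimits of the mapping spectra.

For $\mathcal A=\mathbf 1$, the linear part is $x\mapsto Dx$, the bilinear part is $Dx\otimes Dy$, and they are glued by the Tate diagonal. This is the universal Poincaré structure on finite spectra, which is the tensor unit [HermKI, §§4.1, 5.2].

Finally, the underlying category of $N(S\otimes\mathcal X)$ is graded by $S\times S$, and the duality exchanges the summands $(s,t)$ and $(t,s)$. The Poincaré category is thus graded by unordered pairs. The stabilizer of $\{s,t\}$ contains $G_s\cap G_t$ with index at most two. ∎

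### 3.3. The norm of a Karoubi sequence

We first describe a tensor product of Karoubi sequences $\mathcal A_t\to\mathcal B_t\xrightarrow{p_t}\mathcal Q_t$, indexed by a set $T$ with $n$ elements.

For $J\subset T$, let $\mathcal I_J\subset\bigotimes_t\mathcal B_t$ be the thick subcategory generated by the pure tensors whose $t$-th factor lies in $\mathcal A_t$ for all $t\in J$. Let $\mathcal I_k$ be generated by the $\mathcal I_J$ with $|J|=k$. Since tensor products preserve fully faithful functors and cofibers,

$$\mathcal I_n\simeq\bigotimes_t\mathcal A_t,\qquad\mathcal I_0/\mathcal I_1\simeq\bigotimes_t\mathcal Q_t.$$

**Lemma 3.5.** *The images in $\mathcal I_k/\mathcal I_{k+1}$ of the $\mathcal I_J$ with $|J|=k$ are pairwise orthogonal.*

*Proof.* Let $y=\bigotimes y_t$ be a generator of $\mathcal I_J$. Let $y'$ be the ind-object obtained by replacing $y_t$ with $p_t^*p_ty_t$ for each $t\notin J$. The fiber of $y_t\to p_t^*p_ty_t$ lies in $\operatorname{Ind}(\mathcal A_t)$, so the fiber of $y\to y'$ lies in $\operatorname{Ind}(\mathcal I_{k+1})$.

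Mapping spectra out of compact pure tensors are computed factorwise. Hence $\operatorname{map}(x,y')=0$ whenever $x\in\mathcal I_{J'}$ and $J'\not\subset J$.

Taking $|J'|=k+1$ shows that $y'$ is the localization of $y$ away from $\mathcal I_{k+1}$. So $\operatorname{map}(x,y')$ computes the maps from $x$ to $y$ in the quotient. Taking $|J'|=k$ and $J'\neq J$ gives the result. ∎

**Proposition 3.6.** *Let $\mathcal A\xrightarrow{i}\mathcal B\xrightarrow{p}\mathcal Q$ be a Karoubi sequence of $G$-categories. There are a $G$-category $\mathcal K_+$ and Poincaré–Karoubi sequences of Poincaré $G$-categories*

$$N\mathcal A\longrightarrow N\mathcal B\xrightarrow{\ q\ }\mathcal Z,\qquad\operatorname{Hyp}(\mathcal K_+)\longrightarrow\mathcal Z\xrightarrow{\ r\ }N\mathcal Q,$$

*with $rq\simeq Np$.*

*Proof.* The functor $Ni$ is fully faithful. It identifies $\Lambda_{N\mathcal A}$ with the restriction of $\Lambda_{N\mathcal B}$, because $i$ is fully faithful. Let $\mathcal Z$ be its cofiber. This gives the first sequence and the functor $r$, and $\Lambda_{\mathcal Z}\simeq q_!\Lambda_{N\mathcal B}$.

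We claim that $\Lambda_{\mathcal Z}\to r^*\Lambda_{N\mathcal Q}$ is an equivalence. Consider the map $\Lambda_{N\mathcal B}\to(Np)^*\Lambda_{N\mathcal Q}$, which is

$$\operatorname{map}(b,b')\longrightarrow\operatorname{map}(pb,pb').$$

For fixed $b'$, it is the unit $b'\to p^*pb'$ in $\operatorname{Ind}(\mathcal B)$, which $p_!$ inverts. So its fiber is killed by $(p\otimes1)_!$. Symmetrically, the fiber is killed by $(1\otimes p^{\mathrm{op}})_!$. It is therefore fixed by the colocalizations onto $\operatorname{Ind}(\mathcal A\otimes\mathcal B^{\mathrm{op}})$ and $\operatorname{Ind}(\mathcal B\otimes\mathcal A^{\mathrm{op}})$. Their composite is the colocalization onto $\operatorname{Ind}(\mathcal A\otimes\mathcal A^{\mathrm{op}})$, so the fiber lies in this subcategory and is killed by $q_!$. Hence

$$\Lambda_{\mathcal Z}\simeq q_!\Lambda_{N\mathcal B}\simeq q_!q^*r^*\Lambda_{N\mathcal Q}\simeq r^*\Lambda_{N\mathcal Q},$$

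as claimed.

Now apply Lemma 3.5 to the given sequence and its opposite. The functor underlying $r$ is the Karoubi projection $\mathcal I_0/\mathcal I_2\to\mathcal I_0/\mathcal I_1$. Its kernel $\mathcal K=\mathcal I_1/\mathcal I_2$ is the orthogonal sum of the thick subcategories $\mathcal K_+$ and $\mathcal K_-$ generated by $\mathcal A\otimes\mathcal B^{\mathrm{op}}$ and $\mathcal B\otimes\mathcal A^{\mathrm{op}}$. Both are $G$-stable, and the duality exchanges them.

By the claim, $r_!\Lambda_{\mathcal Z}\simeq\Lambda_{N\mathcal Q}$. So $\mathcal K\to\mathcal Z\to N\mathcal Q$ is Poincaré–Karoubi by Lemma 3.1, where $\mathcal K$ carries the restricted structure. The claim also shows that $\Lambda_{\mathcal K}=0$.

The inclusion of $\mathcal K_+$ is adjoint to an equivariant Poincaré functor $\operatorname{Hyp}(\mathcal K_+)\to\mathcal K$, given by $(x,y)\mapsto x\oplus Dy$. It is an equivalence on underlying categories, hence on bilinear parts. Both linear parts vanish, so it is an equivalence. ∎

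**Theorem 3.7.** *Suppose that $G$ satisfies $\mathrm{FJ}(\mathcal F)$, and let $W$ be an $\mathcal F_2$-acyclic localizing invariant of Poincaré $G$-categories. Then $W=0$ under either of the assumptions (A) and (B) of Theorem 2.9.*

*Proof.* By Lemma 3.2, the invariants $W(-\otimes\mathcal C)$ satisfy the same assumptions. So it suffices to show that $W$ vanishes on the tensor unit.

The functor $W\circ\operatorname{Hyp}$ is an $\mathcal F$-acyclic localizing invariant of $G$-categories, finitary if $W$ is. It vanishes by Theorem 2.9.

Proposition 3.6 now shows that $W\circ N$ is localizing. By Lemmas 3.4 and 2.2 it is $\mathcal F$-acyclic, and it is finitary if $W$ is. A second application of Theorem 2.9 gives $W(N\mathbf 1)=0$, and $N\mathbf 1$ is the unit. ∎

## 4. Assembly maps

### 4.1. The hermitian Farrell–Jones conjecture

*Proof of Theorem 1.1.* Let $W(\mathcal C)$ be the cofiber of the assembly map relative to $\mathcal F_2$. By Lemma 3.2, $W$ is a finitary localizing invariant of Poincaré $G$-categories.

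Fix $\mathcal C$, and let $h$ be the colimit-preserving functor on $G$-spaces with $h(G/H)=E(\mathcal C_{hH})$. Since $E$ preserves sums, $h(S)\simeq E((S\otimes\mathcal C)_{hG})$ for every $G$-set $S$. Hence $W(S\otimes\mathcal C)$ is the cofiber of

$$h(E_{\mathcal F_2}G\times S)\longrightarrow h(S).$$

If the stabilizers of $S$ lie in $\mathcal F_2$, then $E_{\mathcal F_2}G\times S\to S$ is an equivalence of $G$-spaces. So $W$ is $\mathcal F_2$-acyclic, and it vanishes by Theorem 3.7.

For the converse in the last assertion, take for $E$ the K-theory of the underlying stable category, and take $\mathcal C=\operatorname{Hyp}(\mathcal X)$. The resulting assembly map has the K-theoretic assembly map of $\mathcal X$ as a direct summand. ∎

By [BKW26, Theorem 1.7], the K-theoretic assembly map relative to $\mathcal{VC}$ is an equivalence, for all stable coefficients, for each group in the following list.

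**Corollary 4.1.** *The assembly map relative to $\mathcal{VC}$ is an equivalence, for all finitary Karoubi-localizing invariants and all Poincaré coefficients, for the following groups:*

* *hyperbolic groups, and groups acting properly, cocompactly and isometrically on a finite-dimensional CAT(0) space;*
* *virtually solvable groups, and subgroups of $\mathrm{GL}_n(\mathbb Q)$;*
* *lattices in Lie groups with finitely many components;*
* *fundamental groups of manifolds of dimension at most three;*
* *mapping class groups of closed orientable surfaces with finitely many punctures;*
* *all groups obtained from these by subgroups, finite products, free products and filtered colimits.*

**Remark 4.2.** The passage to $\mathcal F_2$ is necessary. Let $\mathcal F$ be the family of cyclic subgroups of the infinite dihedral group. The action of this group on $[-\infty,\infty]$ is finitely $\mathcal F$-amenable: map the interval to the join $\mathbb R*\{\pm\infty\}$, moving more and more slowly from the first factor to the second. So $\mathrm{FJ}(\mathcal F)$ holds by [BKW26]. However, the cofiber of the assembly map relative to $\mathcal F$ in the quadratic L-theory of $\mathbb Z$ is given by Cappell's groups $\mathrm{UNil}_*(\mathbb Z;\mathbb Z,\mathbb Z)$, which are not all zero [Cap74].

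### 4.2. Aspherical complexes and bordism-invariant functors

The additional input is the twisted Shaneson splitting [LNS25, §4.1]. It states that if $E$ is bordism-invariant and Verdier-localizing, and $\mathcal C$ is an idempotent-complete Poincaré category with $\mathbb Z$-action, then $E(\mathcal C)_{h\mathbb Z}\to E(\mathcal C_{h\mathbb Z})$ is an equivalence. It applies in particular to bordism-invariant Karoubi-localizing functors.

We need one lemma to treat invariants which do not preserve infinite sums. Fix a localizing invariant $E$ and a Poincaré $G$-category $\mathcal C$. For a $G$-set $Z$, put $h(Z)=E((Z\otimes\mathcal C)_{hG})$. For a finite-dimensional semi-simplicial $G$-set $Y$, let $h(Y)=|h(Y_\bullet)|$, which is a finite colimit.

**Lemma 4.3.** *Let $Y\to Z$ be a map from a finite-dimensional semi-simplicial $G$-set to a free $G$-set. If its fibers are contractible, then $h(Y)\to h(Z)$ is an equivalence.*

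*Proof.* Write $Z=G\times I$ and $Y=G\times Y'$, where $Y'$ is the preimage of $I$. For a set $J$ we have $h(G\times J)\simeq E(\bigoplus_J\mathcal C)$.

A matrix with entries in $\mathbb N$ and finitely many nonzero entries in each column defines a Poincaré functor $\bigoplus_J\mathcal C\to\bigoplus_{J'}\mathcal C$, by orthogonal sums. Up to equivalence, this is compatible with sums and products of matrices. Since $E$ preserves finite sums, we may group-complete. Thus $J\mapsto h(G\times J)$ extends to an additive functor from free abelian groups to the homotopy category of the target.

The augmented chain complex $\mathbb Z[Y'_\bullet]\to\mathbb Z[I]$ is contractible. Hence, for every object $e$, the augmented complex

$$\pi_*\operatorname{map}(e,h(Y_\bullet))\longrightarrow\pi_*\operatorname{map}(e,h(Z))$$

is exact. The spectral sequence of the finite skeletal filtration shows that $\operatorname{map}(e,h(Y))\to\operatorname{map}(e,h(Z))$ is an equivalence. ∎

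*Proof of Theorem 1.2.* Let $W(\mathcal C)$ be the cofiber of $E(\mathcal C)_{hG}\to E(\mathcal C_{hG})$. It is localizing by Lemma 3.2. By Theorem 3.7, it suffices to show that $W(S\otimes\mathcal C)=0$ whenever $S$ has virtually cyclic stabilizers. Since $G$ is torsion-free, these stabilizers are trivial or infinite cyclic.

If $E$ is finitary, then $W$ preserves sums, and $W(G/H\otimes\mathcal C)$ is the cofiber of $E(\mathcal C)_{hH}\to E(\mathcal C_{hH})$. This vanishes by the Shaneson splitting.

Suppose instead that $BG$ has a finite model. Let $X$ be its universal cover, viewed as a semi-simplicial $G$-set with finitely many orbits of simplices, all free. Since $E$ preserves finite sums, $W(S\otimes\mathcal C)$ is the cofiber of $h(X\times S)\to h(S)$.

Define a free semi-simplicial $G$-set $L\to S$ of dimension at most one as follows. Over a free orbit, $L$ is the orbit itself. Over an orbit $G/\langle t\rangle$ with $t\ne1$, put $L_0=L_1=G$, with face maps $g\mapsto g$ and $g\mapsto gt$. The fibers of $L\to S$ are points and lines.

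Let $G/\langle t_j\rangle$, $j\in J$, be the non-free orbits of $S$. Let the generator of $\mathbb Z$ act on $\bigoplus_J\mathcal C$ by $t_j$ on the $j$-th summand. The map $h(L)\to h(S)$ is the direct sum of an identity map and the $B\mathbb Z$-assembly map of this single category. It is therefore an equivalence.

Now consider the bi-semi-simplicial $G$-set $X_p\times L_q$ and the commutative square

$$\begin{array}{ccc}
|h(X_\bullet\times L_\bullet)|&\longrightarrow&h(L)\\
\downarrow&&\downarrow\\
h(X\times S)&\longrightarrow&h(S).
\end{array}$$

Lemma 4.3 applies to $X\times L_q\to L_q$ for each $q$, and to $X_p\times L\to X_p\times S$ for each $p$. So the top and left maps are equivalences, and hence so is the bottom one.

For the last assertion, let $G=\pi_1K$. In both cases $K$ is a finite model of $BG$, so $G$ is torsion-free. The group satisfies $\mathrm{FJ}(\mathcal{VC})$ by [BKW26]. It has a finite-dimensional model of $E_{\mathcal{VC}}G$ by [JPL06] in the hyperbolic case and by [Lüc09] in the CAT(0) case. The vanishing of $E(\ker\Phi_F)$ follows from (1.1). ∎

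### 4.3. Overgroups of finite index

In this subsection, an *acyclic invariant* is a finitary $\mathcal{VC}$-acyclic localizing invariant of stable categories with group action.

A group satisfies $\mathrm{FJ}(\mathcal{VC})$ if and only if all its acyclic invariants vanish. One direction is Theorem 2.9. For the other, the cofiber of the K-theoretic assembly map is acyclic, by the argument of §4.1. As before, it suffices to check that all acyclic invariants vanish on $\mathbf 1$.

*Proof of Theorem 1.3.* The condition passes from a group to its subgroups: an acyclic invariant of the subgroup, composed with restriction, is an acyclic invariant of the group with the same value on $\mathbf 1$. We may therefore assume that the given subgroup $H$ is normal. We argue by induction on its index $n$, the case $n=1$ being trivial.

Let $V$ be an acyclic invariant of $G$, and let $H\subset G'\subsetneq G$. The composite of $V$ with induction from $G'$ is an acyclic invariant of $G'$, by Lemma 2.2. It vanishes by the inductive hypothesis. Thus $V(G/G'\otimes\mathcal X)=0$ for all $\mathcal X$.

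Let $N_H^G$ denote the fiberwise tensor product along the finite covering $BH\to BG$. It sends an $H$-category $\mathcal A$ to a $G$-category $\bigotimes_{t\in G/H}\mathcal A$, in which $G$ permutes the factors. It preserves filtered colimits and $\mathbf 1$.

Given a Karoubi sequence $\mathcal A\to\mathcal B\to\mathcal Q$ of $H$-categories, the filtration $(\mathcal I_k)$ of $N_H^G\mathcal B$ from §3.3 is $G$-stable. By Lemma 3.5, $\mathcal I_k/\mathcal I_{k+1}$ is graded by the $k$-element subsets of $G/H$. For $0<k<n$, their stabilizers are proper subgroups containing $H$. So $V$ vanishes on these quotients by Lemma 2.2, and $V\circ N_H^G$ is localizing.

If $S$ is an $H$-set with virtually cyclic stabilizers, then $N_H^G(S\otimes\mathcal X)$ is graded by the coinduced $G$-set $\operatorname{Map}_H(G,S)$. This set admits an $H$-map to $S$. Its stabilizers therefore meet $H$ in virtually cyclic groups, so they are virtually cyclic.

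Hence $V\circ N_H^G$ is an acyclic invariant of $H$, and $V(\mathbf 1)=V(N_H^G\mathbf 1)=0$. ∎
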